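\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\omg}{\omega_1}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\res}{{\restriction}}

\title[Locally compact and Lindel\"of \lowercase{a}D, non D-spaces]{Locally compact and Lindel\"of \lowercase{a}D, non D-spaces in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{D-spaces, aD-spaces, linearly D-spaces, Lindel\"of spaces, elementary submodels}
\subjclass[2020]{54D20, 54A35, 54G20}

\begin{document}

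\begin{abstract}
We construct in ZFC a locally countable, locally compact, 0-dimensional $T_2$ space of size $\cont$ which is aD and not linearly D. Under $\mathfrak b=\omg$ we obtain one of size $\omg$. D.~Soukup had such a space under $(\diamondsuit^*)$. We also construct, again in ZFC, a regular hereditarily Lindel\"of space which is not a D-space, and a non-D topological group whose countable power is Lindel\"of. This settles the D-space problem, of which Tsaban recently gave a consistent solution.
\end{abstract}

\maketitle

\section{Introduction}

D-spaces go back to van Douwen and Pfeffer \cite{vdp}; the surveys \cite{eis,gg} describe the subject. The weaker property \emph{aD} was introduced by Arhangel'skii and Buzyakova \cite{arhadd}, and Arhangel'skii \cite{arhcov} asked whether the two properties differ for Tychonoff spaces. Assuming $(\diamondsuit^*)$, D.~Soukup \cite[Theorem 5.2]{sou} found a locally countable, locally compact, 0-dimensional aD-space of size $\omg$ which is not even \emph{linearly D} in the sense of Guo and Junnila \cite{linD}. Later he used club guessing to obtain scattered aD, non linearly D-spaces in ZFC \cite{sou2}, but these are neither locally countable nor locally compact. This leaves the following two parts of \cite[Problem 5.15]{sou}.\\

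\textbf{Problem A.} Does ZFC prove that some locally countable, locally compact $T_2$ space is aD without being (linearly) D?\\

\textbf{Problem B.} Can such a space consistently have size less than $\cont$?\\

In Section \ref{lcsec} we answer both in the affirmative.

\begin{thm}\label{mainlc}
There is a locally countable, locally compact, 0-dimensional $T_2$ space of size $\cont$ which is aD and not linearly D. If $\mathfrak b=\omg$, then there is also such a space of size $\omg$.
\end{thm}

Every Lindel\"of space is aD. So the strongest way to separate the two properties is to give a negative answer to the \emph{D-space problem}; see \cite[Problem 14]{hm} and \cite[Question 1]{eis}.\\

\textbf{Problem C.} Is every regular (hereditarily) Lindel\"of space a D-space?\\

Soukup and Szeptycki \cite{ss} constructed from $\diamondsuit$ a hereditarily Lindel\"of $T_2$ space which is not D. Recently Tsaban \cite{tsa} constructed a regular one from CH, and announced that $\mathfrak d=\omg$ suffices. He left open whether it is consistent that all regular hereditarily Lindel\"of spaces are D. In Sections \ref{lindsec} and \ref{hlsec} we show that no additional axiom is needed.

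\begin{thm}\label{maingroup}
There is a subgroup $X$ of the Cantor cube $2^{\cont}$ such that $|X|=\cont$ and $X^\omega$ is Lindel\"of, but $X$ is not a D-space.
\end{thm}

\begin{thm}\label{mainhl}
There is a hereditarily Lindel\"of, 0-dimensional $T_2$ space of size at most $\cont$ and net weight $\omg$ which is not a D-space.
\end{thm}

These two proofs share two devices with Tsaban's \cite[Section 2]{tsa}: the neighborhood assignment of Lemma \ref{nonD}, and the use of truncated points as accumulation points of uncountable families. He uses CH to deal with the countable families of basic open sets one at a time. We make no such enumeration; at each of $\omg$ stages we treat all the sets which are closed discrete at that stage. The proof of Theorem \ref{maingroup} is self-contained. For Theorem \ref{mainhl} we also need the coloring from Moore's solution of the L-space problem \cite{moore}. Section \ref{lcsec} is independent of the later sections.

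\section{Definitions}\label{defsec}

All spaces are $T_2$. A map $U$ which assigns to each point $x$ of a space $X$ an open set $U(x)\ni x$ is an \emph{open neighborhood assignment}, or ONA.

\begin{dfn}
A space $X$ is a \emph{D-space} iff every ONA $U$ admits a closed discrete $D\subseteq X$ with $X=\bigcup U[D]$. It is \emph{linearly D} iff this holds for those $U$ whose range is a chain under inclusion.
\end{dfn}

\begin{dfn}
Let $\cU$ be an open cover of $X$. Call a closed $F\subseteq X$ \emph{$\cU$-coverable} iff there are a closed discrete $A\subseteq F$ and a map $\phi:A\to\cU$ such that $a\in\phi(a)$ for $a\in A$ and $F\subseteq\bigcup\phi[A]$. The space is \emph{aD} iff all closed sets are $\cU$-coverable for all open covers $\cU$.
\end{dfn}

To see that Lindel\"of spaces are aD, cover $F$ by $\{U_n:n<\omega\}\subseteq\cU$ and pick a point from each nonempty set $F\cap U_n\setminus\bigcup_{m<n}U_m$. The next lemma is proved in the same way as the countable sum theorem for D-spaces \cite{borges}.

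\begin{lemm}\label{sum}
Let $\cU$ be an open cover of $X$. Suppose that the closed set $F$ is the union of closed sets $Y_n$ $(n<\omega)$, and that every closed subset of every $Y_n$ is $\cU$-coverable. Then $F$ is $\cU$-coverable.
\end{lemm}
\begin{proof}
By recursion choose $A_n$ and $\phi_n$ witnessing that $Y_n\setminus\bigcup_{m<n}W_m$ is $\cU$-coverable, and put $W_n=\bigcup\phi_n[A_n]$. The open sets $W_m$ cover $F$, and $W_m$ contains $A_m$ and misses $A_n$ for $n>m$. Hence the $A_n$ form a disjoint, locally finite family, and $\bigcup_nA_n$ and $\bigcup_n\phi_n$ are as required.
\end{proof}

In Sections \ref{lindsec} and \ref{hlsec} the points of our spaces are sets. For finite sets $F$ and $G$ we write
$$x\in[F,G]\quad\text{iff}\quad F\subseteq x\text{ and }x\cap G=\emptyset.$$
Any family of sets is given the topology whose base consists of the traces of the classes $[F,G]$. Thus subfamilies are subspaces. A family of subsets of a set $\Gamma$ is, via characteristic functions, a subspace of $2^\Gamma$; in particular it is 0-dimensional and $T_2$. For such a family only $F,G\subseteq\Gamma$ are needed.

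\begin{lemm}[{cf.\ \cite[Section 2]{tsa}}]\label{nonD}
Let $X$ be a family of sets. If every closed discrete $D\subseteq X$ is a subset of some $x\in X$, then $X$ is not a D-space.
\end{lemm}
\begin{proof}
No set is an element of itself, so $U(y)=\{x\in X:y\notin x\}$ defines an ONA. If $D\subseteq x$, then $x\notin\bigcup U[D]$.
\end{proof}

By a \emph{model} we mean a countable elementary submodel $M$ of $H(\theta)$, where $\theta$ is a large enough regular cardinal. We use the following standard facts. Finite subsets of $M$ belong to $M$, and countable elements of $M$ are subsets of $M$. The set $\delta=M\cap\omg$ is a limit ordinal. If $A\in M$ and $\delta\in A\subseteq\omg$, then $A$ is uncountable and $A\cap\delta$ is infinite.

Whenever sets $X_\alpha$ are indexed by ordinals, we write $X_{<\alpha}=\bigcup_{\beta<\alpha}X_\beta$ and $X_{\le\alpha}=X_{<\alpha+1}$.

\section{On Problems A and B}\label{lcsec}

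We isolate a combinatorial object, which we call a guessing system, and prove the following:
\begin{enumerate}
\item a guessing system yields a locally countable, locally compact aD, non linearly D-space of the same size;
\item there is a guessing system of size $\cont$;
\item if $\mathfrak b=\omg$, then there is one of size $\omg$.
\end{enumerate}
As in \cite{sou}, our spaces consist of closed discrete levels, and a large level is used to index a subcover. The new point is that we guess sets of \emph{pairs}. This replaces both the MAD families and the pressing down argument of \cite{sou}.

Let $C$ be the Cantor set $2^\omega$ and put $C_s=\{r\in C:s\subseteq r\}$ for $s\in2^{<\omega}$. Let $Z=\omg\times C$ carry the product topology, where $\omg$ has the order topology, and let $\rho:Z\to C$ be the projection. A subset of $Z$ is \emph{bounded} iff it lies in $\alpha\times C$ for some $\alpha<\omg$. For $X\subseteq Z$ put $X_\alpha=X\cap(\{\alpha\}\times C)$.

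We say that $R\subseteq Z\times Z$ \emph{enters} $W\subseteq Z$ iff $R\cap(W\times W)\neq\emptyset$. For a limit ordinal $\delta\le\omg$ let
$$K_\delta(R)=\{r\in C: R\text{ enters }(\alpha,\delta)\times C_{r\res n}\text{ for all }\alpha<\delta\text{ and }n<\omega\}.$$
This is a closed subset of $C$. By elementarity, if $M$ is a model, $R\in M$ and $\delta=M\cap\omg$, then
\begin{equation}\label{reflect}
K_{\omg}(R)\subseteq K_\delta(R\cap M).
\end{equation}

\begin{dfn}
A \emph{guessing system of size $\kappa$} consists of an unbounded $X\subseteq Z$ with $|X|=\kappa$ and countable sets $L_p$ $(p\in X)$ such that:
\begin{enumerate}[(i)]
\item $\rho$ is countable-to-one on $X$;
\item if $p\in X_\delta$, then $L_p\subseteq X_{<\delta}$, and every neighborhood of $p$ in $Z$ contains all but finitely many points of $L_p$;
\item if $R\subseteq X\times X$ and $K_{\omg}(R)\cap\rho[X]$ is uncountable, then for some $\delta<\omg$ there are $\kappa$ many $p\in X_\delta$ which catch $R$.
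\end{enumerate}
Here $p$ \emph{catches} $R$ iff $R$ enters $L_p\setminus E$ for every finite set $E$.
\end{dfn}

\begin{thm}\label{system}
If $(X,\langle L_p:p\in X\rangle)$ is a guessing system, then $X$ has a locally countable, locally compact, 0-dimensional topology, finer than the one inherited from $Z$, which is aD and not linearly D.
\end{thm}
\begin{proof}
Let $\kappa=|X|$. We refine the topology by the method of Juh\'asz, Kunen and Rudin \cite{jkr} and van Douwen \cite{vd}. For $p\in X$ fix a decreasing base $\{W_n(p):n<\omega\}$ of clopen neighborhoods of $p$ in $Z$.

By recursion on $\delta$ we define for $p\in X_\delta$ a countable set $B_p$ with $p\in B_p\subseteq\{p\}\cup X_{<\delta}$. List $L_p$ without repetitions as $q_0,q_1,\dots$; the list may be finite or empty. Choose $n_i$ so that $W_{n_i}(q_i)\subseteq W_j(p)$ whenever $j\le i$ and $q_i\in W_j(p)$. Put
$$P_i=B_{q_i}\cap W_{n_i}(q_i)\quad\text{and}\quad B_p=\{p\}\cup\bigcup_iP_i.$$
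By (ii), each $W_j(p)$ contains all but finitely many of the $P_i$.

Declare $G\subseteq X$ open iff for every $p\in G$ there is $n$ with $B_p\cap W_n(p)\subseteq G$. This is a topology finer than the one inherited from $Z$, so it is $T_2$. By induction on $\delta$, each $B_p$ is open and compact: the $P_i$ are open and compact by the inductive hypothesis, and every neighborhood of $p$ contains all but finitely many of them. So the sets $B_p\cap W_n(p)$ form a base of countable, compact, open sets. Each $X_\delta$ is closed discrete, each $X_{\le\delta}$ is clopen, and every neighborhood of $p$ contains all but finitely many points of $L_p$. From now on $X$ carries this topology.

\begin{clm}\label{large}
If $A\subseteq X$ is unbounded, then $A$ has $\kappa$ many accumulation points in some $X_\delta$.
\end{clm}
\begin{proof}
Let $R=\{(a,a):a\in A\}$ and $K=K_{\omg}(R)$. Each point of $A\setminus\rho^{-1}[K]$ lies in a bounded set of the form $A\cap\rho^{-1}[C_s]$. There are only countably many $s$, so $A\setminus\rho^{-1}[K]$ is bounded. Hence $A\cap\rho^{-1}[K]$ is uncountable, and by (i) so is $K\cap\rho[X]$. Now apply (iii). If $p$ catches $R$, then $L_p\cap A$ is infinite, so $A$ accumulates to $p$.
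\end{proof}

\begin{clm}
$X$ is not linearly D.
\end{clm}
\begin{proof}
Let $U(p)=X_{\le\delta}$ for $p\in X_\delta$. The range of this ONA is a chain. If $D$ is closed discrete, then $D$ is bounded by Claim \ref{large}. So $\bigcup U[D]$ is bounded, while $X$ is not.
\end{proof}

\begin{clm}
$X$ is aD.
\end{clm}
\begin{proof}
Given an open cover $\cU$, let
$$R=\{(a,b)\in X\times X:\text{no member of $\cU$ contains both $a$ and $b$}\}.$$
No point $p$ catches $R$, since a member of $\cU$ containing $p$ contains all but finitely many points of $L_p$. By (iii) and (i), the set $E=X\cap\rho^{-1}[K_{\omg}(R)]$ is countable.

Let $\Sigma$ be the set of those $s\in2^{<\omega}$ for which there is $\alpha<\omg$ such that $R$ does not enter $(\alpha,\omg)\times C_s$. Fix one $\alpha$ which works for all $s\in\Sigma$ and satisfies $E\subseteq X_{\le\alpha}$. Then $X$ is the union of the countably many closed sets
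$$X_\beta\quad(\beta\le\alpha)\qquad\text{and}\qquad Y_s=X\cap\bigl((\alpha,\omg)\times C_s\bigr)\quad(s\in\Sigma).$$
Any two points of $Y_s$ lie in a common member of $\cU$. By Lemma \ref{sum} it suffices to show that a closed subset $H$ of one of these sets is $\cU$-coverable.

If $H$ is bounded, then it is a countable union of closed discrete sets, and Lemma \ref{sum} applies. Otherwise $H\subseteq Y_s$ for some $s\in\Sigma$. By Claim \ref{large} there is $\delta$ such that the closed discrete set $A=H\cap X_\delta$ has size $\kappa$. Take a surjection $h:A\to H$, and for $a\in A$ choose $\phi(a)\in\cU$ containing both $a$ and $h(a)$. Then $H\subseteq\bigcup\phi[A]$.
\end{proof}
The theorem follows.
\end{proof}

\begin{center}
$\star$
\end{center}

For each limit $\delta<\omg$ fix an increasing sequence $\langle\delta_n:n<\omega\rangle$ cofinal in $\delta$.

\begin{prop}\label{sysc}
There is a guessing system of size $\cont$ on which $\rho$ is one-to-one.
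\end{prop}
\begin{proof}
Consider the pairs $(\delta,Q)$ where $\delta<\omg$ is a limit, $Q\subseteq(\delta\times C)^2$ is countable, and $K_\delta(Q)$ is uncountable. Every limit $\delta$ occurs in such a pair: take for $Q$ the diagonal of a countable dense subset of $\delta\times C$. List the pairs as $\langle(\delta^\zeta,Q^\zeta):\zeta<\cont\rangle$, each one $\cont$ times. Uncountable closed subsets of $C$ have size $\cont$, so we can choose pairwise distinct $r^\zeta\in K_{\delta^\zeta}(Q^\zeta)$. Let
$$X=\{(\delta^\zeta,r^\zeta):\zeta<\cont\}.$$
This set is unbounded and $\rho$ is one-to-one on it.

Let $p=(\delta,r)=(\delta^\zeta,r^\zeta)$. If $Q^\zeta\not\subseteq X\times X$, put $L_p=\emptyset$. Otherwise choose for each $n$ a pair $(a_n,b_n)\in Q^\zeta$ with $a_n,b_n\in(\delta_n,\delta)\times C_{r\res n}$, and put $L_p=\{a_n,b_n:n<\omega\}$. Then (ii) holds, and in the second case $p$ catches $Q^\zeta$.

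To check (iii), let $R\subseteq X\times X$ with $K_{\omg}(R)$ uncountable. Take a model $M\ni R$ and let $\delta=M\cap\omg$. By \eqref{reflect} the pair $(\delta,R\cap M)$ is listed $\cont$ times. Each occurrence gives a new point of $X_\delta$ which catches $R$.
\end{proof}

The use of an unbounded family in the next proof follows an idea of Todor\v cevi\'c \cite{tod}.

\begin{prop}\label{sysb}
If $\mathfrak b=\omg$, then there is a guessing system of size $\omg$.
\end{prop}
\begin{proof}
Fix a $<^*$-increasing, unbounded sequence $\langle f_\xi:\xi<\omg\rangle$ in $\omega^\omega$ and distinct points $r_\xi\in C$ $(\xi<\omg)$. Let
$$X=\{(\alpha,r_\xi):\alpha\le\xi<\omg\}.$$
Then $X$ is unbounded and (i) holds. For limit $\delta$ enumerate $\{(\alpha,r_\xi):\alpha\le\xi<\delta\}$ as $\{e^\delta_i:i<\omega\}$, and for $p=(\delta,r_\xi)\in X$ put
$$L_p=\bigcup_{n<\omega}\Bigl(\{e^\delta_i:i\le f_\xi(n)\}\cap\bigl((\delta_n,\delta)\times C_{r_\xi\res n}\bigr)\Bigr).$$
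For all other points put $L_p=\emptyset$. Condition (ii) is clear.

Let $R\subseteq X\times X$, let $K=K_{\omg}(R)$, and suppose that $r_\xi\in K$ for uncountably many $\xi$. Take a model $M$ containing $R$ and $\langle r_\xi:\xi<\omg\rangle$, and let $\delta=M\cap\omg$. Then $X\cap M=\{e^\delta_i:i<\omega\}$. By \eqref{reflect} there is $g\in\omega^\omega$ such that $R$ enters
$$\{e^\delta_i:i\le g(n)\}\cap\bigl((\delta_n,\delta)\times C_s\bigr)$$
whenever $s\in2^n$ and $C_s\cap K\ne\emptyset$. Only countably many $\xi$ satisfy $f_\xi\le^*g$. So there are uncountably many $\xi\ge\delta$ such that $r_\xi\in K$ and $f_\xi(n)>g(n)$ for infinitely many $n$. For each of them, $(\delta,r_\xi)$ catches $R$.
\end{proof}

Theorem \ref{mainlc} follows from Theorem \ref{system} and Propositions \ref{sysc} and \ref{sysb}. It answers Problem A. It also answers Problem B, since $\mathfrak b=\omg<\cont$ holds in the Cohen model.\\

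\textbf{Remark:} The space of size $\cont$ is submetrizable, because $\rho$ is a continuous injection. Its size cannot be lowered in ZFC: under MA every locally countable, locally compact aD-space of size less than $\cont$ is a D-space \cite[Proposition 5.13]{sou}.

\section{On Problem C for Lindel\"of spaces}\label{lindsec}

In this section we prove Theorem \ref{maingroup}. In view of Lemma \ref{nonD}, we build a family of sets in which every closed discrete subset is itself a point. First we give a criterion for the Lindel\"of property, proved by a standard kind of reflection argument.

Say that a family $Y$ of subsets of $\Gamma$ \emph{satisfies $(*)$} iff
\begin{itemize}
\item[$(*)$] every uncountable family $\cG$ of pairwise disjoint finite subsets of $\Gamma$ has a countable subfamily $\cG_0$ such that each $x\in Y$ is disjoint from some member of $\cG_0$.
\end{itemize}

\begin{lemm}\label{lind}
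If $Y\subseteq\mathcal P(\Gamma)$ is closed under taking subsets and satisfies $(*)$, then $Y$ is Lindel\"of.
\end{lemm}
\begin{proof}
Let $P$ be a set of pairs $(F,G)$ of finite subsets of $\Gamma$ such that the corresponding sets $[F,G]$ cover $Y$. Take a model $M$ containing $\Gamma$, $Y$ and $P$. We show that the pairs in $P\cap M$ suffice.

Let $x\in Y$. Since $x\cap M\in Y$, there is $(F,G)\in P$ with $x\cap M\in[F,G]$. Put $G_0=G\cap M$. Then $F,G_0\in M$ and $x\in[F,G_0]$. If $G=G_0$, we are done. Otherwise $G\setminus M$ belongs to the family
$$\mathcal H=\{H\in[\Gamma]^{<\omega}:H\neq\emptyset\text{ and }(F,G_0\cup H)\in P\},$$
which is an element of $M$. Take a maximal pairwise disjoint subfamily $\cG\in M$ of $\mathcal H$. If $\cG$ were countable, then $\bigcup\cG\subseteq M$ would be disjoint from $G\setminus M$, contradicting maximality. So $(*)$ provides a countable $\cG_0\subseteq\cG$. We may take $\cG_0\in M$, and then $\cG_0\subseteq M$. Pick $H\in\cG_0$ disjoint from $x$. Then $(F,G_0\cup H)\in P\cap M$ and $x\in[F,G_0\cup H]$.
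\end{proof}

\begin{proof}[Proof of Theorem \ref{maingroup}]
By recursion on $\alpha<\omg$ define:
\begin{itemize}
\item $\cD_\alpha$ is the family of all countable, closed discrete subsets of the space $X_{<\alpha}$;
\item $X_\alpha$ is the family of all finite unions of members of $\bigcup_{\beta\le\alpha}\cD_\beta$.
\end{itemize}
Let $X=\bigcup_{\alpha<\omg}X_\alpha$. The families $X_\alpha$ increase with $\alpha$. Each $X_\alpha$ consists of countable subsets of $X_{<\alpha}$ and is closed under subsets and finite unions. So $X$ is an ideal of countable subsets of $X$. With symmetric difference as the operation, it is a subgroup of $2^X$.

By induction $|X_\alpha|\le\cont$. The space $X_{<\omega}$ consists of the hereditarily finite sets. The von Neumann integers converge to $\omega\notin X_{<\omega}$, so they form a closed discrete subset of $X_{<\omega}$. Hence $\mathcal P(\omega)\subseteq X_\omega$ and $|X|=\cont$.

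\begin{clm}\label{trunc1}
If $y\in X$ and $\delta<\omg$, then $y\cap X_{<\delta}\in X_\delta$.
\end{clm}
\begin{proof}
We may assume that $y\in\cD_\gamma$ for some $\gamma$. If $\gamma\le\delta$, then $y\cap X_{<\delta}=y\in X_\delta$. If $\gamma>\delta$, then $y\cap X_{<\delta}$ is closed discrete in the subspace $X_{<\delta}$ of $X_{<\gamma}$, so it belongs to $\cD_\delta$.
\end{proof}

\begin{clm}\label{star}
$X$ satisfies $(*)$, with $\Gamma=X$.
\end{clm}
\begin{proof}
We may assume that $\cG=\{G_\xi:\xi<\omg\}$, where the sets $G_\xi=\{y^i_\xi:i<n\}$ are pairwise disjoint and $n\ge1$. Take models $M_j$ $(j<\omega)$ containing $\langle X_\alpha:\alpha<\omg\rangle$ and $\langle y^i_\xi:i<n,\ \xi<\omg\rangle$ such that the ordinals $M_j\cap\omg$ are pairwise distinct. We show that $\cG_0=\cG\cap\bigcup_jM_j$ works.

Let $x\in X$, say $x=\bigcup_{l<k}x_l$ with $k\geq1$ and $x_l\in\cD_{\beta_l}$. Choose $M=M_j$ so that $\delta=M\cap\omg$ differs from all the $\beta_l$. Note that $X\cap M\subseteq X_{<\delta}$. For each $i<n$ and $l<k$ we find a set $A_{i,l}\in M$ such that
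\begin{equation}\label{avoid}
\delta\in A_{i,l}\subseteq\omg,\quad\text{and}\quad y^i_\xi\in x_l\text{ for at most one }\xi\in A_{i,l}\cap\delta.
\end{equation}
Write $y=y^i_\delta$ and $\beta=\beta_l$.

\emph{Case 1: $\beta<\delta$ and $y\notin X_{<\beta}$.} Then $\beta\in M$. Since $x_l\subseteq X_{<\beta}$, we can take $A_{i,l}=\{\xi<\omg:y^i_\xi\notin X_{<\beta}\}$.

\emph{Case 2: $\beta>\delta$ or $y\in X_{<\beta}$.} We first check that $b=y\cap M$ is a point of $X_{<\beta}$. If $y\in X_{<\beta}$, this holds because $X_{<\beta}$ is closed under subsets. If $\beta>\delta$, then $b\subseteq y\cap X_{<\delta}\in X_\delta$ by Claim \ref{trunc1}, so $b\in X_\delta\subseteq X_{<\beta}$.

As $x_l$ is closed discrete in $X_{<\beta}$, there are finite $F,G$ such that $b\in[F,G]$ and at most one element of $x_l$ lies in $[F,G]$. We have $F\subseteq b\subseteq M$, so
$$A_{i,l}=\{\xi<\omg:y^i_\xi\in[F,G\cap M]\}$$
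belongs to $M$. It contains $\delta$, because $y\cap M=b$. If $\xi\in A_{i,l}\cap\delta$, then $y^i_\xi$ is a countable element of $M$. Hence it is a subset of $M$, and so $y^i_\xi\in[F,G]$. The points $y^i_\xi$ are distinct for distinct $\xi$, and \eqref{avoid} follows.

Now $A=\bigcap_{i,l}A_{i,l}$ belongs to $M$ and contains $\delta$, so $A\cap\delta$ is infinite. By \eqref{avoid}, for all but finitely many $\xi\in A\cap\delta$ the set $G_\xi\in\cG_0$ is disjoint from $x$.
\end{proof}

\begin{clm}\label{power}
$X^\omega$ is Lindel\"of.
\end{clm}
\begin{proof}
The map $\langle x_m:m<\omega\rangle\mapsto\bigcup_m(\{m\}\times x_m)$ is a homeomorphism of $X^\omega$ onto a family $Y\subseteq\mathcal P(\omega\times X)$ which is closed under subsets. By Lemma \ref{lind} it is enough to check $(*)$ for $Y$.

Let $\cG$ be an uncountable disjoint family of finite subsets of $\omega\times X$. We may assume that for some $k<\omega$ all its members are nonempty subsets of $k\times X$. Each point of $X$ lies in the projections of at most $k$ members of $\cG$. So after shrinking $\cG$ again we may assume that these projections are pairwise disjoint. By Claim \ref{star} there is a countable $\cG_0\subseteq\cG$ such that each element of $X$ misses the projection of some member of $\cG_0$. Given $\langle x_m:m<\omega\rangle\in X^\omega$, apply this to $\bigcup_{m<k}x_m\in X$.
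\end{proof}

\begin{clm}
$X$ is not a D-space.
\end{clm}
\begin{proof}
Let $D\subseteq X$ be closed discrete. By Claim \ref{power} the space $X$ is Lindel\"of, so $D$ is countable. Hence $D\subseteq X_{<\alpha}$ for some $\alpha<\omg$, and then $D\in\cD_\alpha\subseteq X$. Apply Lemma \ref{nonD} with $x=D$.
\end{proof}
This finishes the proof of Theorem \ref{maingroup}.
\end{proof}

\textbf{Remark:} This space is not hereditarily Lindel\"of, since $\{\{y\}:y\in X\}$ is an uncountable discrete subspace.

\section{On Problem C for hereditarily Lindel\"of spaces}\label{hlsec}

To prove Theorem \ref{mainhl} we change the previous construction in two ways. We thicken the closed discrete sets, which gives each level a countable network. We also add to each point a pattern determined by Moore's coloring, which handles the subspaces that meet uncountably many levels.

For $a\in[\omg]^k$ let $a(0)<\dots<a(k-1)$ be its increasing enumeration, and write $a<\alpha$ for $\max a<\alpha$. We need the following special case of Moore's theorem.

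\begin{thm}[{\cite[Theorem 5.3]{moore}}]\label{moore}
There is $o:[\omg]^2\to2$ with the following property. If $1\le k<\omega$, $\cA\subseteq[\omg]^k$ is uncountable and pairwise disjoint, $B\subseteq\omg$ is uncountable and $\chi:k\to2$, then there are $a\in\cA$ and $\alpha\in B$ such that $a<\alpha$ and $o(a(i),\alpha)=\chi(i)$ for all $i<k$.
\end{thm}

\begin{cor}\label{color}
There is $c:[\omg]^2\to\omega$ with the following property. If $1\le k<\omega$, $\cA\subseteq[\omg]^k$ is uncountable and pairwise disjoint, and $m_0,\dots,m_{k-1}<\omega$, then there are a countable $\cA_0\subseteq\cA$ and $\alpha^*<\omg$ such that for every $\alpha\in[\alpha^*,\omg)$ some $a\in\cA_0$ satisfies
\begin{equation}\label{pattern}
a<\alpha\quad\text{and}\quad c(a(i),\alpha)=m_i\text{ for all }i<k.
\end{equation}
\end{cor}
\begin{proof}
For $\beta<\alpha$ let $c(\beta,\alpha)$ be the least $m$ with $o(\omega\cdot\beta+m,\omega\cdot\alpha)=1$, and let it be $0$ if there is no such $m$. Suppose that the conclusion fails for $\cA$ and $m_0,\dots,m_{k-1}$. Then we can choose by recursion $a_\xi\in\cA$ and $\alpha_\xi>a_\xi$ for $\xi<\omg$ so that
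\begin{itemize}
\item $\min a_\xi>\alpha_\zeta$ for all $\zeta<\xi$;
\item no $a_\zeta$ with $\zeta\le\xi$ satisfies \eqref{pattern} for $\alpha=\alpha_\xi$.
\end{itemize}
So \eqref{pattern} fails for all pairs $(a_\zeta,\alpha_\xi)$. Now apply Theorem \ref{moore} to the pairwise disjoint sets $\{\omega\cdot a_\zeta(i)+j:i<k,\ j\le m_i\}$ and to $B=\{\omega\cdot\alpha_\xi:\xi<\omg\}$, prescribing the value $1$ where $j=m_i$ and $0$ elsewhere. This gives a pair $(a_\zeta,\alpha_\xi)$ satisfying \eqref{pattern}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainhl}]
Fix $c$ as in Corollary \ref{color}. By recursion on $\delta<\omg$ we define pairwise disjoint families $X_\delta$, called \emph{levels}, and countable algebras $\cN_\delta=\{N^\delta_m:m<\omega\}$ of subsets of $X_\delta$. Repetitions in the enumeration are allowed. Let $\sigma_\delta$ be the auxiliary topology on $X_\delta$ with base $\cN_\delta$. Unless $\sigma_\delta$ is mentioned, topological terms refer to the topology of Section \ref{defsec}. We preserve the following conditions:
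\begin{enumerate}[(i)]
\item each $x\in X_\delta$ is a subset of $X_{<\delta}$, and $x\cap X_\beta$ is $\sigma_\beta$-clopen for all $\beta<\delta$;
\item $\cN_\delta$ is a network for $X_\delta$.
\end{enumerate}
By (ii), $\sigma_\delta$ is finer than the topology of $X_\delta$, and any two disjoint finite subsets of $X_\delta$ are separated by a member of the algebra $\cN_\delta$.

Suppose that we have reached stage $\delta$.

\begin{dfn}
A set $S\subseteq X_{<\delta}$ is \emph{$\delta$-thin} iff
\begin{itemize}
\item $S\cap X_\beta$ is $\sigma_\beta$-clopen for all $\beta<\delta$, and
\item every point of $X_{<\delta}$ has a neighborhood $W$ such that $W\cap S$ meets only finitely many levels.
\end{itemize}
\end{dfn}

For $\delta\le\alpha<\omg$ put $T^\delta_\alpha=\bigcup_{\beta<\delta}N^\beta_{c(\beta,\alpha)}$, and let
$$X_\delta=\{T^\delta_\alpha\cup S:\delta\le\alpha<\omg\text{ and $S$ is $\delta$-thin}\}\setminus X_{<\delta}.$$
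Then (i) holds. Let $\cN_\delta$ be the algebra of subsets of $X_\delta$ generated by the sets
$$\{x\in X_\delta:N\subseteq x\}\quad\text{and}\quad\{x\in X_\delta:N\cap x=\emptyset\},\qquad N\in\bigcup_{\beta<\delta}\cN_\beta.$$
If $x\in X_\delta$ and $z\in X_\beta$ with $\beta<\delta$, then by (i) there is $N\in\cN_\beta$ containing $z$ which is either contained in $x$ or disjoint from $x$. This gives (ii) and completes the recursion.

Let $X=\bigcup_{\delta<\omg}X_\delta$. This is a 0-dimensional $T_2$ space. By (i), a point of $X_\delta$ is determined by the members of $\bigcup_{\beta<\delta}\cN_\beta$ which it contains, so $|X|\le\cont$. By (ii), each $X_{<\delta}$ has a countable network, and $X$ has a network of size at most $\omg$.

Say that $x$ and $x'$ \emph{agree on} $N$ iff $N\subseteq x\cap x'$ or $N\cap(x\cup x')=\emptyset$. Say that $x$ is \emph{constant on} $N$ iff $N\subseteq x$ or $N\cap x=\emptyset$. If $x\in X_\delta$ and $\beta\geq\delta$, then $x\cap X_\beta=\emptyset$. Together with (i), this shows:
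\begin{equation}\label{const}
\text{if $x\in X$ and $z\in X_\beta$, then $x$ is constant on some $N\in\cN_\beta$ with $z\in N$.}
\end{equation}

\begin{clm}\label{trunc2}
If $y\in X$ and $\delta<\omg$, then $y\cap X_{<\delta}\in X_{\le\delta}$.
\end{clm}
\begin{proof}
If $y\in X_{\le\delta}$, then $y\cap X_{<\delta}=y$. Otherwise $y=T^\gamma_\alpha\cup S$, where $\delta<\gamma\le\alpha$ and $S$ is $\gamma$-thin. Then $S\cap X_{<\delta}$ is $\delta$-thin and $y\cap X_{<\delta}=T^\delta_\alpha\cup(S\cap X_{<\delta})$.
\end{proof}

\begin{clm}\label{hl}
$X$ is hereditarily Lindel\"of.
\end{clm}
\begin{proof}
Suppose not. Then there are points $x_\xi\in X$ and finite sets $F_\xi,G_\xi\subseteq X$ for $\xi<\omg$ such that
\begin{equation}\label{right}
x_\xi\in[F_\xi,G_\xi],\quad\text{and}\quad x_\eta\notin[F_\xi,G_\xi]\text{ whenever }\xi<\eta.
\end{equation}
Each $X_{<\delta}$ is hereditarily Lindel\"of, so it contains only countably many of the $x_\xi$. We first pass to uncountable subsequences several times, each time reindexing increasingly by $\omg$.

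Let $a_\xi$ be the set of those $\beta$ for which $F_\xi\cup G_\xi$ meets $X_\beta$. We may assume that the $a_\xi$ form a $\Delta$-system with root $r$. Let $E=\bigcup_{\beta\in r}X_\beta$. By \eqref{const}, the set $(F_\xi\cup G_\xi)\cap E$ is covered by finitely many members of $\bigcup_{\beta\in r}\cN_\beta$ on each of which $x_\xi$ is constant. There are only countably many possibilities for this finite family and for the constant values, so we may assume that they do not depend on $\xi$. Then $x_\eta\in[F_\xi\cap E,G_\xi\cap E]$ for all $\xi$ and $\eta$. Thus \eqref{right} remains true if we remove $E$ from all $F_\xi$ and $G_\xi$.

So we may assume that the $a_\xi$ are pairwise disjoint and have the same size $k$. By \eqref{right} we have $k\ge1$. We may also assume that $G_\xi=\{z^j_\xi:j<n\}$ for a fixed $n\geq0$. Finally, since $\cN_\beta$ separates disjoint finite subsets of $X_\beta$, we may assume that there are fixed $m_0,\dots,m_{k-1}$ with
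\begin{equation}\label{sep}
N^{a_\xi(i)}_{m_i}\cap(F_\xi\cup G_\xi)=F_\xi\cap X_{a_\xi(i)}\quad\text{for all $\xi<\omg$ and $i<k$.}
\end{equation}

Take a model $M$ containing $c$, the sequence $\langle X_\beta,\langle N^\beta_m:m<\omega\rangle:\beta<\omg\rangle$, and the sequences just defined. Let $\delta=M\cap\omg$. Then $\cN_\beta\subseteq M$ for $\beta<\delta$, and $a_\xi\subseteq\delta$ for $\xi<\delta$. Choose $\eta\geq\delta$ such that $x_\eta\in X_\gamma$ for some $\gamma>\delta$, and write
$$x_\eta=T^\gamma_\alpha\cup S,\quad\text{where $\alpha\ge\gamma$ and $S$ is $\gamma$-thin.}$$
We will find $\xi<\delta$ with $x_\eta\in[F_\xi,G_\xi]$, contradicting \eqref{right}.

First we avoid $S$. Fix $j<n$. By Claim \ref{trunc2}, the set $b=z^j_\delta\cap X_{<\delta}$ is a point of $X_{\le\delta}\subseteq X_{<\gamma}$. So there are finite $F,G$ such that $b\in[F,G]$ and the elements of $S$ lying in $[F,G]$ belong to finitely many levels. Note that $F\subseteq X_{<\delta}$. By \eqref{const}, the set $(F\cup G)\cap X_{<\delta}$ is covered by a finite family $\mathcal F\subseteq\bigcup_{\beta<\delta}\cN_\beta$ on each member of which $z^j_\delta$ is constant. Let
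$$A_j=\{\xi<\omg:z^j_\xi\text{ and }z^j_\delta\text{ agree on every }N\in\mathcal F\}.$$
This set is definable from $\mathcal F\in M$ and the finitely many constant values, so $A_j\in M$. Clearly $\delta\in A_j$.

If $\xi\in A_j\cap\delta$, then $z^j_\xi\in X_{<\delta}$, and hence $z^j_\xi\subseteq X_{<\delta}$. Therefore $z^j_\xi$ and $b$ have the same intersection with $F\cup G$, that is, $z^j_\xi\in[F,G]$. For distinct $\xi$ the points $z^j_\xi$ lie in distinct levels. It follows that $z^j_\xi\in S$ for only finitely many $\xi\in A_j\cap\delta$.

The set $\{\xi<\omg:\xi\in A_j\text{ for all }j<n\}$ belongs to $M$ and contains $\delta$, so it is uncountable. Removing finitely many ordinals below $\delta$ from it, we obtain an uncountable $A\in M$ such that
$$G_\xi\cap S=\emptyset\quad\text{for all }\xi\in A\cap\delta.$$

Now apply Corollary \ref{color} to $\cA=\{a_\xi:\xi\in A\}\in M$ and $m_0,\dots,m_{k-1}$. By elementarity we can take $\cA_0$ and $\alpha^*$ in $M$. Then $\cA_0\subseteq\{a_\xi:\xi\in A\cap\delta\}$ and $\alpha^*<\delta<\alpha$. So there is $\xi\in A\cap\delta$ with $c(a_\xi(i),\alpha)=m_i$ for all $i<k$. Since $a_\xi\subseteq\delta\subseteq\gamma$, condition \eqref{sep} gives
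$$T^\gamma_\alpha\cap(F_\xi\cup G_\xi)=F_\xi.$$
Together with $G_\xi\cap S=\emptyset$, this shows that $x_\eta\in[F_\xi,G_\xi]$, the desired contradiction.
\end{proof}

\begin{clm}
$X$ is not a D-space.
\end{clm}
\begin{proof}
Let $D\subseteq X$ be closed discrete. By Claim \ref{hl} it is countable, so $D\subseteq X_{<\delta}$ for some $\delta<\omg$. The space $X_{<\delta}$ is 0-dimensional and Lindel\"of. Hence it has a partition $\mathcal P$ into relatively clopen sets, each containing at most one point of $D$. For $d\in D\cap X_\beta$ use (ii) to choose $N_d\in\cN_\beta$ which contains $d$ and lies inside a member of $\mathcal P$. Let $S=\bigcup_{d\in D}N_d$.

For each $P\in\mathcal P$ the set $P\cap S$ is either empty or equal to a single $N_d$. In particular it meets at most one level. For $\beta<\delta$ the sets $P\cap X_\beta$ form a $\sigma_\beta$-open cover of $X_\beta$, and $S\cap P\cap X_\beta\in\cN_\beta$ for each $P$. So $S\cap X_\beta$ is $\sigma_\beta$-clopen. Thus $S$ is $\delta$-thin, and $x=T^\delta_\delta\cup S$ is a point of $X_{\le\delta}$ with $D\subseteq x$. Apply Lemma \ref{nonD}.
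\end{proof}

Spaces with a countable network are D-spaces (see \cite{gg}), so the net weight of $X$ is exactly $\omg$. This finishes the proof of Theorem \ref{mainhl}.
\end{proof}

Regular hereditarily Lindel\"of spaces are perfectly normal and hereditarily paracompact. Hence we have the following.

\begin{cor}
In ZFC there is a perfectly normal, hereditarily paracompact, hereditarily aD-space which is not a D-space. In particular, no covering property which follows from paracompactness implies property D for Tychonoff spaces.
\end{cor}

\begin{center}
$\star$
\end{center}

The bound $\cont$ in Theorems \ref{maingroup} and \ref{mainhl} cannot be lowered in ZFC. Indeed, Lindel\"of spaces of size less than $\mathfrak d$ are Menger, Menger spaces are D-spaces \cite[Corollary 2.7]{aur}, and $\mathfrak d=\cont$ is consistent. We have not determined the least possible size of the examples in every model of set theory, and we do not know the answers to the following.

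\begin{prob}
\begin{enumerate}
\item Does ZFC give a regular Lindel\"of non D-space of size $\mathfrak d$?
\item Does ZFC give a locally countable, locally compact aD, non D-space of size $\mathfrak b$?
\item Does ZFC give a first countable, regular, Lindel\"of non D-space?
\end{enumerate}
\end{prob}

\end{document}
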